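\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\til}{\widetilde}
\newcommand{\ep}{\epsilon}

\title{Cannon--Thurston Maps from Convex Hulls of Subsurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that Kleinian groups arising from pared manifolds with incompressible boundary have Cannon--Thurston maps, and that the ending laminations determine their point preimages. The surface group case is proved along the way. No model manifold is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has three goals:\\
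1) To reduce the study of Cannon--Thurston maps for pared manifolds to surface subgroups by summing a geometric series (Theorem \ref{red}).\\
2) To settle the case of surface groups by a degree argument, with accidental parabolics allowed from the start (Theorem \ref{surf}).\\
3) To deduce the main theorem of Das and Mj \cite{DM}, stated below. The doubly degenerate case, excluded there, needs no separate treatment.

\medskip
\noindent{\bf Theorem \ref{main}:} {\it Let $(M,P)$ be a pared manifold with incompressible boundary. Let $N$ be any hyperbolic structure on it and $M_{gf}$ a geometrically finite one. Then $i:\til{M_{gf}}\to\til N$ extends continuously to the compactifications. Two boundary points have the same image exactly when they are related by $\RR$, the smallest closed equivalence relation that relates the two endpoints of every leaf of every lift of an ending lamination of $N$.}
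\medskip

The proof in \cite{DM} combines a reduction theorem for relatively hyperbolic spaces with Mj's theorems on surface groups \cite{Mj1,Mj2}. Those theorems rest on the bi-Lipschitz model \cite{Min,BCM}, split geometry and the ladder construction. The treatment of general Kleinian groups in \cite{Mj3} quotes all of this. We use none of it, and we neither need nor reprove the abstract reduction theorem of \cite{DM}. Besides the classical theory of ends and pleated surfaces, we quote the covering theorem, two results of Anderson and Tukia on limit sets, and Minsky's length bound along one ray in the curve graph. These are stated in Section \ref{pared}.

Here is the idea for a doubly degenerate closed surface group. Take a geodesic ray $\beta_0,\beta_1,\dots$ in the curve graph converging to an ending lamination. A point $p\in\Hyp^2$ lies in a complementary region of the lifts of $\beta_i$, and the stabilizer of this region has a convex hull $K_i\subset\Hyp^3$. Consecutive hulls meet, and they recede from the core quickly enough for their diameters to be summable. So they converge to a point of $S^2$. The two ends give two such points, and the rays towards them define a proper map $\Hyp^2\times\R\to\Hyp^3$ of degree one. A distant lift of a closed geodesic therefore spans a small separating wall, and whatever lies behind the wall is small too. This gives continuity, and the same walls give the point preimages.

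Several ingredients have predecessors. Summing diameters, and the estimate \eqref{neuter}, go back to Floyd \cite{Fl}. The reduction by coning off ends is Klarreich's \cite{Kl}, and Lemma \ref{chain} is a form of her Proposition 4.3. Lemma \ref{progress} is a variant of the linear progress estimates of Bowditch \cite{Bow} and Brock--Bromberg \cite{BB}. Lemma \ref{hull} is the counterpart of the graph quasiconvexity of split components in \cite{Mj1}, which is the closest earlier work. Following a point through the regions cut out by a varying curve is an idea of Leininger--Mj--Schleimer \cite{LMS}. Our limiting maps resemble the endpoint maps of quasigeodesic flows \cite{Fr} and the zippers of Calegari--Loukidou \cite{CL}. Separating walls built from a model metric appear in \cite{CT} and in work of Miyachi and Souto (see \cite[\S1.1]{Mj3}). The new point is that walls can be built from the hulls alone, with a degree computation in place of the ladder.

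\section{Background}

The letters $C,c$ denote positive constants that may change from line to line. They may depend on the manifolds under discussion.

\subsection{Convex Sets and Horoballs}

We use the closed Klein ball $\Hyp^3\cup S^2$, where hyperbolic and Euclidean convexity agree. Let $\diam_x$ be Euclidean diameter in the model centred at $x$; we omit $x$ when it is a fixed base point. Taking convex hulls does not change diameters. A convex set $K$ not containing $x$ lies in a half-space at distance $d(x,K)$ from $x$, so
\begin{equation}\label{vis}
\diam_x K\le 4e^{-d(x,K)}.
\end{equation}
Conversely, a set that meets $S^2$ and has small $\diam_x$ is far from $x$.

Let $X$ be the complement in $\Hyp^3$ of a family of disjoint open horoballs, with path metric $d_X$. A geodesic excursion of length $l$ into a horoball can be replaced by a horospherical segment of length $2\sinh(l/2)$. Since $\sinh$ is superadditive,
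\begin{equation}\label{neuter}
d_X(x,y)\le 2\sinh\big(d(x,y)/2\big)\le e^{d(x,y)/2}\qquad(x,y\in X).
\end{equation}

\begin{lemma}\label{sum}
Let $K_n,K_{n+1},\dots$ be convex hulls of infinite closed subsets of $S^2$, each meeting the next. Let $x\in X$, and suppose $d_X(x,K_i\cap X)\ge t_i>0$. Then, for a universal constant $C$,
\[
\diam_x\bigcup_{i\ge n} K_i\le C\sum_{i\ge n} t_i^{-2}+C\Big(\sum_{i\ge n} t_i^{-3/2}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
Write $K=K_i$ and $t=t_i$. If $d(x,K)\ge2\log(t/2)$, then $\diam_xK\le16/t^2$.

Otherwise, by \eqref{neuter}, the point $y\in K$ nearest to $x$ lies in one of the horoballs $B$. Take upper half-space coordinates $(u,s)$ with $B=\{s>1\}$ and $x=(0,r_B)$, so that $r_B=e^{-d(x,B)}$. By \eqref{neuter} again $d_X(x,(0,1))<t/2$, so $|u|\ge t/2$ on $K\cap\partial B$. As $K$ has no extreme points in $\Hyp^3$, the point $y$ lies in the convex hull of $K\cap\partial B$ and the centre $\xi_B=\infty$. Thus $y$ and $\xi_B$ lie in the half-space $|u|^2+s^2\ge t^2/4$, whose distance from $x$ is $\log(t/2r_B)$. Applying \eqref{vis} to this half-space and to $K$ gives
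\[
\diam_x(K\cup\{\xi_B\})\le16r_B/t.
\]
In this case enlarge $K_i$ by adding $\xi_B$.

Join any two points of the union by a shortest chain of the resulting sets. No centre belongs to more than two sets of such a chain. In the Poincar\'e ball centred at $x$ the horoballs are disjoint balls of diameter at least $r_B$, so $\sum_Br_B^3\le8$. Add the diameters along the chain and apply H\"older's inequality to the terms $r_B/t_i$.
\end{proof}

\subsection{Cannon--Thurston Maps}\label{ct}

Let $\rho_0,\rho_1$ be discrete faithful actions of a group $G$ on hyperbolic spaces, with base points both denoted $o$. For a subgroup $H$, let $\Lambda_0(H),\Lambda_1(H)$ be its limit sets. Let
\[
\partial H\subset\Lambda_0(H)\times\Lambda_1(H)
\]
be the set of limits of pairs $(\rho_0(g_n)o,\rho_1(g_n)o)$ with $g_n\to\infty$ in $H$. It is compact, independent of the base points, and projects onto both factors. We say that $H$ has a {\bf Cannon--Thurston map} if $\partial H$ is the graph of a function $\Lambda_0(H)\to\Lambda_1(H)$. Such a function is automatically continuous.

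In Theorem \ref{main}, $\rho_0$ and $\rho_1$ are the actions of $G=\pi_1M$ given by $M_{gf}$ and $N$. As in \cite{DM}, $M_{gf}$ is replaced by its convex core, and $i$ is a proper equivariant map taking the horoballs over the cusps into the corresponding horoballs. A Cannon--Thurston map for $G$ extends $i$ continuously. Indeed, outside the horoballs $i$ is at bounded distance from the orbit map. A sequence of distinct horoballs shrinks, in both actions, together with a sequence of nearby orbit points. Within a single horoball, properness sends points tending to the centre to points tending to the centre.

\subsection{Pared Manifolds}\label{pared}

Let $(M,P)$ be a pared manifold with $\partial M\setminus P$ incompressible. A hyperbolic structure $N$ on it is a complete hyperbolic metric on the interior of $M$ whose parabolics are exactly the nontrivial elements conjugate into $P$. Passing to a finite cover does not affect Theorem \ref{main}, and elementary groups are trivial to handle. So we assume that $M$ is orientable and $G$ is non-elementary.

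By Thurston and Bonahon \cite{Th,Bon}, $N$ is the union of its cusps, a compact core identified with $M$, and one product {\bf end} for each component $R$ of $\partial M\setminus P$. A {\bf geometrically finite} end meets the convex core in a bounded set. It faces a surface $\Omega_R/\pi_1R$, where $\Omega_R$ is a component of the domain of discontinuity. Every other end is {\bf degenerate} and has an {\bf ending lamination}. This is a minimal filling lamination on $R$, contained in every Hausdorff limit of simple closed curves whose geodesics exit the end. Its complementary regions are ideal polygons and crowns.

A {\bf Kleinian surface group} is a discrete faithful orientation-preserving action of $\pi_1S$ on $\Hyp^3$, where $S$ is compact and orientable, $\chi(S)<0$ and $\partial S$ is parabolic. Let $N^0$ be its quotient $N$ with only the peripheral cusps removed. Then $N^0=S\times\R$, and each remaining, {\bf accidental}, cusp lies in one of the halves $N^+=S\times[0,\infty)$ and $N^-=S\times(-\infty,0]$. The accidental cusps on either side determine a multicurve on $S$, and each complementary subsurface faces an end on that side. We write $X,X^\pm\subset\Hyp^3$ for the preimages of $N^0,N^\pm$. A {\bf curve} is an essential non-peripheral simple closed curve, and $\beta^*$ is the closed geodesic in $N$ representing $\beta$. Every non-parabolic curve is realized by a pleated surface \cite{CEG}.

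We quote four results. The subgroups to which we apply the first two are finitely generated subgroups of surface groups, so they are topologically tame.

\begin{theorem}[Thurston, Canary \cite{Can}]\label{cover}
Let $N'\to N$ be a covering of hyperbolic $3$-manifolds, with $N'$ topologically tame and $N$ of infinite volume. Each degenerate end of $N'$ has a neighbourhood that finitely covers a neighbourhood of a degenerate end of $N$.
\end{theorem}

The ending lamination upstairs is then the lift of the one downstairs, as one sees by lifting an exiting sequence of curves.

\begin{theorem}[Anderson {\cite[Theorem C]{An}}]\label{anderson}
Let $H,H'$ be non-elementary topologically tame subgroups of a Kleinian group of infinite covolume. Every point of $\Lambda(H)\cap\Lambda(H')$ that is not a parabolic fixed point lies in $\Lambda(H\cap H')$.
\end{theorem}

\begin{theorem}[Tukia \cite{Tu}]\label{tukia}
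An isomorphism of geometrically finite groups that preserves parabolics in both directions induces an equivariant homeomorphism of limit sets.
\end{theorem}

\begin{theorem}[Minsky {\cite[Lemma 7.9]{Min}}]\label{minsky}
Suppose that $\chi(S)\le-3$ and that $N^+$ is a degenerate end with ending lamination $\lambda$. Then the curve graph of $S$ contains a geodesic ray $\beta_0,\beta_1,\dots$ converging to $\lambda$ whose vertices have uniformly bounded length in $N$.
\end{theorem}

Here curves are adjacent when they are disjoint, and the ray is taken along the main geodesic of the hierarchy. The geodesics $\beta_i^*$ exit $N^+$, since they have bounded length and no other end has lamination $\lambda$.

\section{The Reduction and Kleinian Groups}

\subsection{The Reduction Theorem}

Let $G,\rho_0,\rho_1$ be as in Theorem \ref{main}. An {\bf end subgroup} is the stabilizer of a lift of a degenerate end of $N$. A {\bf cusp subgroup} is a maximal parabolic subgroup; it trivially has a Cannon--Thurston map.

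The idea is to join $1$ to a distant element by a shortest chain of cosets of these subgroups. The $k$-th coset is exponentially small in both actions. So either the chain converges to a single point in each action, or the limit is governed by one coset.

\begin{theorem}\label{red}
If every end subgroup has a Cannon--Thurston map, then $G$ has one, say $\Phi$. Moreover, if $\Phi(a)=\Phi(b)$ with $a\ne b$, there are end or cusp subgroups $H,H'$ and a point $e$ with $a,e\in\Lambda_0(H)$, $e,b\in\Lambda_0(H')$ and $\Phi(e)=\Phi(a)$.
\end{theorem}

Fix a finite generating set of $G$ and representatives $H_j$ of the conjugacy classes of end and cusp subgroups. A {\bf piece} is a coset $gH_j$ or a pair $\{g,gs\}$ with $s$ a generator. Let $\hat d$ be the graph metric on $G$ in which elements of a common piece are adjacent. The next two lemmas hold for either action. We put $o$ in the interior of the lifted core, and write $K(Q)$ for the closed convex hull of $Qo$.

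\begin{lemma}\label{label}
There is a map $\pi:K(G)\cap\Hyp^3\to G$ with $\pi(go)=g$ such that, for all pieces $Q$:
\begin{enumerate}
\item $\hat d(\pi x,\pi y)\le C\,d(x,y)+C$;
\item $\hat d(\pi x,Q)\le C$ for $x\in K(Q)\cap\Hyp^3$.
\end{enumerate}
Only finitely many of the sets $K(Q)$ meet a given compact subset of $\Hyp^3$. A parabolic point of $G$ lying in $K(Q)$ is a parabolic point of the stabilizer of $Q$.
\end{lemma}

\begin{proof}
Choose uniformly separated horoballs over the cusps, and enlarge the core to contain the part of $K(G)/G$ in the geometrically finite ends. For $x$ in the lifted core, let $\pi(x)o$ be a nearest orbit point. Any other $x$ lies in a closed horoball or a closed lift of a degenerate end; give it the label of a core point of that set. The core points of one horoball or end lie within bounded distance of $Qo$ for some piece $Q$. A horoball and an end that meet share a core point. So the choices change $\pi$ by a bounded amount in $\hat d$.

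For (1), cut a unit segment where it enters or leaves a horoball. This gives boundedly many parts. A part outside the horoballs either lies in one end, or consists of a stretch between two core points and at most two segments each lying in one end. In all cases the label changes boundedly.

Let $H$ be the stabilizer of $Q$. For each $D$ there is $D'$ such that the $D$-neighbourhood of $K(Q)$ lies in the union of
\begin{itemize}
\item the $D'$-neighbourhood of $Qo$,
\item the horoballs centred at parabolic points of $H$, and
\item finitely many $H$-orbits of lifted degenerate ends.
\end{itemize}
This is clear for pairs and for cusp subgroups. For an end subgroup it follows from Theorem \ref{cover}, because a neighbourhood of the convex core of $\Hyp^3/H$ consists of a compact set, cusps and degenerate ends. The listed horoballs also form finitely many $H$-orbits, so (2) follows. If $K(Q)$ comes within $D$ of $o$, then $Qo$ comes within $D'$ of $o$, and this happens for finitely many $Q$. For the last assertion, apply the description to a ray towards the parabolic point.
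\end{proof}

Together with \eqref{vis}, the lemma gives
\begin{equation}\label{decay}
\diam_xK(Q)\le Ce^{-c\,\hat d(\pi x,Q)}.
\end{equation}
A {\bf chain} is a sequence of pieces $Q_k\supset\{g_{k-1},g_k\}$, where $g_0,\dots,g_m$ is a $\hat d$-geodesic. At most $2r+C$ of its terms come within $\hat d$-distance $r$ of any one element.

\begin{lemma}\label{chain}
There is $D$ such that, for every chain, the convex hull of $\bigcup_kK(Q_k)$ lies in the $D$-neighbourhood of this union.
\end{lemma}

\begin{proof}
Suppose a point $x$ of the hull is at distance more than $D$ from the union. The geometric mean of \eqref{vis} and \eqref{decay} gives $\diam_xK(Q_k)\le Ce^{-D/2}e^{-c\,\hat d(\pi x,Q_k)}$. The union is connected, so summing shows that its hull has $\diam_x\le Ce^{-D/2}$. But the hull contains the centre $x$ and points at Euclidean distance at least $\tanh D$ from it. This is impossible for large $D$.
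\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Let $(a,z)\in\partial G$ be the limit of a sequence $g_n$, and take chains $Q^n_1,Q^n_2,\dots$ from $1$ to $g_n$. By \eqref{decay}, $\diam K(Q^n_k)\le Ce^{-ck}$ in both actions. Pass to a subsequence so that, for each $k$, the pieces $Q^n_k$ are eventually constant, or pairwise distinct, or undefined. The index $k=1$ is constant.

\smallskip
\noindent{\bf Case 1: there is a last constant index.} Let $Q$ be its piece and $H$ the stabilizer of $Q$. For each later index, $\diam K(Q^n_k)\to0$ by Lemma \ref{label}. By dominated convergence the sum of these diameters tends to $0$ in both actions. So $(a,z)$ is a limit of elements of $Q$, that is, $(a,z)\in\partial H$.

\smallskip
\noindent{\bf Case 2: infinitely many indices are constant.} Work in either action, and let $y$ be the corresponding coordinate of $(a,z)$. Let $k$ be a constant index and $g$ an element of its piece. The segments $[go,g_no]$ converge to the ray $[go,y)$. By Lemma \ref{chain}, each point $x$ of this ray is, for large $n$, within $D+1$ of some $K(Q^n_l)$ with $l\ge k$. Hence $\hat d(1,\pi x)\ge k-C$. Rays to $y$ are asymptotic and $k$ is arbitrarily large, so $\hat d(1,\pi x)\to\infty$ along $[o,y)$. By Lemma \ref{label}, $y$ lies in the limit set of no end or cusp subgroup.

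Suppose that a second pair in Case 2, the limit of $g_n'$, has the same coordinate $y$. Take $x\in[o,y)$ with $r=\hat d(1,\pi x)$ large. The argument above, with $k=1$, shows that for large $n$ both chains pass within bounded $\hat d$-distance of $\pi x$. So $g_n$ is joined to $g_n'$ by the two tails and boundedly many further pieces, all at $\hat d$-distance at least $r-C$ from $1$. Their diameters sum to at most $Ce^{-cr}$ in both actions. Letting $r\to\infty$ shows that the two pairs are equal.

\smallskip
Thus two distinct pairs that share a coordinate $y$ both fall under Case 1. Say they lie in $\partial H$ and $\partial H'$. Then $y$ is also the corresponding coordinate of a pair in $\partial H\cap\partial H'$. If $y$ is not parabolic, this follows from Theorem \ref{anderson}. If it is, both groups contain parabolics fixing $y$ by Lemma \ref{label}. These lie in one cusp subgroup, and we take its pair of fixed points.

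If $y$ is the first coordinate, the three pairs coincide because $\partial H$ and $\partial H'$ are graphs, a contradiction. So $\partial G$ is a graph. If $y$ is the second coordinate, the third pair supplies the point $e$.
\end{proof}

\subsection{Degenerate Ends}

In this subsection $N$ is the quotient of a Kleinian surface group $\pi_1R$, with $\chi(R)\le-3$, and $N^+$ is a degenerate end with lamination $\lambda$. There may be accidental cusps in $N^-$. Give $R$ a finite-area hyperbolic metric in which each boundary component is a geodesic or is replaced by a cusp, and let $\til R\subset\Hyp^2$ be its universal cover. A {\bf standard cusp} of a hyperbolic surface is one bounded by a horocycle of length $1$. Simple closed geodesics avoid standard cusps.

We fix the size of the cusps of $N$ as follows. There is $L\ge1$ such that, on any complete finite-area hyperbolic surface of the type of $R$, every point outside the standard cusps lies on a loop of length at most $L$ freely homotopic to a curve. (Use a Bers pants decomposition.) The $\ep$-thin part is the set of points on essential loops of length less than $\ep$. Take $\ep<1$ below the Margulis constant and so small that any loop in $N$ of length at most $L$ that comes within distance $1$ of an $\ep$-thin component is homotopic into that component. This depends only on the type of $R$. The cusps of $N$ are the $\ep$-thin cusps.

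\begin{prop}\label{endmap}
There is a continuous equivariant map $\phi:\til R\to S^2$ with the following properties.
\begin{enumerate}
\item For compact $A\subset\til R$, the geodesic rays $r$ from a fixed compact subset of $\Hyp^3$ to $\phi(A)$ satisfy $d(r(t),X^-)\to\infty$, uniformly as $t\to\infty$.
\item The map $\phi$ is constant on each lifted leaf of $\lambda$. It sends each boundary line and each standard horodisc to the corresponding parabolic point.
\end{enumerate}
\end{prop}

Let $\beta_i$ be the ray of Theorem \ref{minsky}. Discarding initial terms, we may assume that each $\beta_i$ crosses every accidental curve. Let $\Sigma_i$ be a pleated surface realizing $\beta_i$, and $\Sigma_i^c$ the complement of its standard cusps. By the choice of $\ep$, the unit neighbourhood of $\Sigma_i^c$ in $N$ lies in $N^0$. This applies in particular to $\beta_i^*$.

A {\bf cell} is the closure of a non-peripheral $\ep$-thin component of $N$, or a closed unit ball of the path metric of $N^0$ about an $\ep$-thick point. Let $d_e(x,y)$ be the least number of cells in a sequence from $x$ to $y$, each meeting the next. A path of length $l$ in $N^0$ gives such a sequence of at most $2l+2$ cells. Define the {\bf height} on $N^0$, and by lifting on $X$, by
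\[
h=d_e(\cdot,N^-),\qquad\text{and put}\qquad h_i=\min_{\beta_i^*}h.
\]
The cells meeting $N^+$ are compact, and those meeting a given compact subset of $N^+$ have bounded union. So $h$ is proper on $N^+$, and $h_i\to\infty$.

We use the bounded diameter lemma in the following form.

\smallskip
\noindent$(*)$ {\it Let $Z\to N$ be a $1$-Lipschitz map from a connected complete hyperbolic surface of bounded area. Suppose that the $\ep$-thin cusps of $Z$ map outside $N^0$, and that each $\ep$-thin collar maps to a subset of $N^0$ of bounded $d_e$-diameter. Then the part of the image in $N^0$ has bounded $d_e$-diameter.}
\smallskip

Indeed, the thick part of $Z$ has boundedly many components, of bounded diameter and connected to each other by collars, and \eqref{neuter} bounds $d_e$ on each. Each collar of $\Sigma_i$ maps into a cell. Hence $|h-h_i|\le C$ on $\Sigma_i\cap N^0$.

\begin{lemma}\label{progress}
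For every $r\ge0$, at most $C(r+1)$ indices $i$ satisfy $h_i\le r$.
\end{lemma}

\begin{proof}
We first show that a cell meets boundedly many $\Sigma_i$. If $\Sigma_i$ meets a thin cell, the choice of $\ep$ shows that the core of the cell is a curve of length at most $L$ on $\Sigma_i$. Suppose $\Sigma_i$ meets a ball cell. The meeting point is outside the $\ep$-thin cusps of $\Sigma_i$, so it is at bounded distance from $\Sigma_i^c$. Hence some curve of length at most $L$ on $\Sigma_i$ is represented by a loop of bounded length at the centre of the ball. The centre is thick, so there are boundedly many classes of such loops.

In either case the cell determines boundedly many curves, one of which has length at most $L$ on $\Sigma_i$. As $\beta_i$ also has bounded length on $\Sigma_i$, that curve is at bounded distance from $\beta_i$ in the curve graph. The $\beta_i$ form a geodesic, so there are boundedly many such $i$.

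Now choose a ray going out $N^+$ on which $h>r+C$, and a shortest sequence of cells from $N^-$ to its initial point. On the $k$-th cell we have $h\ge k-1$. The ray, a path through these cells, and a ray going out $N^-$ form a proper line in $N^0$. Each $\Sigma_i$ meets this line, since it represents the generator of $H_2(R\times\R,\partial R\times\R)$. If $C<h_i\le r$, then $0<h\le r+C$ on $\Sigma_i\cap N^0$, so $\Sigma_i$ meets one of the first $r+C+1$ cells. Only finitely many $i$ have $h_i\le C$.
\end{proof}

An {\bf $i$-region} is the closure of a component of the complement in $\til R$ of the lifts of the geodesic $\beta_i$. For such a region $U$, let $G_U$ be its stabilizer, $\Lambda_U\subset S^2$ the limit set of $G_U$, and $K_U$ the convex hull of $\Lambda_U$.

\begin{lemma}\label{hull}
For every $i$-region $U$, we have $h\ge h_i-C$ on $K_U\cap X$.
\end{lemma}

\begin{proof}
Since $\beta_i$ crosses every accidental curve, all parabolics of $G_U$ are peripheral in $R$, and $G_U$ is geometrically finite by Theorem \ref{cover}. Compare it, by Theorem \ref{tukia}, with the corresponding Fuchsian subgroup for the metric of $\Sigma_i$. We see that $\Lambda_U$ is a Cantor set. Adding to it the axes in $\Hyp^3$ of the lifts of $\beta_i$ that bound $U$, we obtain a continuous image $J\subset K_U$ of a circle. The set $J$ stays connected when one point of $\Lambda_U$ is removed.

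Let $\partial K_U$ be the boundary of $K_U$ in $\Hyp^3$; if $K_U$ is planar, we count both sides as usual. It is the complement of a Cantor set in a sphere. So $Z=\partial K_U/G_U$ is a connected hyperbolic surface of area at most $4\pi|\chi(R)|$, with a $1$-Lipschitz map to $N$. We check that $(*)$ applies. The cusps of $Z$ map into peripheral cusps, and a collar whose core is loxodromic maps into a cell.

Take a point in any other collar, and a simple loop of length less than $\ep$ through it, homotopic to the core. The loop lifts to $\partial K_U$ either as a closed curve or as a line inside an open peripheral horoball. In the first case let $v$ be a point of the lift. In the second let $v$ be the centre of the horoball, and add it to the lift. Either way we obtain a Jordan curve $\sigma$ on the sphere $\partial K_U\cup\Lambda_U$. There are points of $\Lambda_U$ on both sides of $\sigma$, because the loop bounds neither a disc nor a once-punctured disc in $Z$.

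The cone on $\sigma$ from $v$ is a singular disc in $K_U$ spanning $\sigma$, so it separates the two sides of $\sigma$ in $K_U$. It meets $S^2$ at most in $v$. By the connectivity of $J$ noted above, it meets one of the axes. In the second case this is impossible, since $\beta_i^*\subset N^0$. In the first case the given point maps within $\ep$ of $\beta_i^*$. So the whole collar maps into the unit neighbourhood of $\beta_i^*$, and $(*)$ applies.

The lift of $\Sigma_i^c$ is a connected subset of $X$. It contains the axes, but it is not contained in $K_U$, since $\pi_1R$ has a larger limit set than $G_U$. So it meets $\partial K_U$. By $(*)$ we conclude that $h\ge h_i-C$ on $\partial K_U\cap X$.

Finally let $y\in K_U\cap X$. Follow a shortest sequence of cells from $y$ to $X^-$, and continue in $X^-$ to a point outside $K_U$. This path meets $\partial K_U$, and $h\le h(y)$ along it.
\end{proof}

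\begin{proof}[Proof of Proposition \ref{endmap}]
For $p\in\til R$, choose an $i$-region $U_i\ni p$ for each $i$. As $\beta_i$ and $\beta_{i+1}$ are disjoint, the frontier of $U_i\cap U_{i+1}$ in $\til R$ contains a lift of one of them. The stabilizer of that lift preserves both regions, so its axis lies in $K_{U_i}\cap K_{U_{i+1}}$.

By Lemma \ref{hull}, $d_X(X^-,K_{U_i}\cap X)\ge ch_i$ for large $i$. By Lemma \ref{progress}, the series $\sum h_i^{-3/2}$ over these $i$ converges. Let $T_n$ be the closed convex hull of $\bigcup_{i\ge n}K_{U_i}$. Lemma \ref{sum} gives numbers $\delta_n\to0$, independent of $p$ and of the choices, such that
\begin{equation}\label{tail}
\diam_xT_n\le\delta_n\qquad\text{for all }x\in X^-.
\end{equation}
So the $K_{U_i}$ converge to a point $\phi(p)\in S^2$. Any two choices of regions can be interleaved, so they give the same point, and $\phi$ is equivariant. By \eqref{tail}, the image of an $n$-region has diameter at most $2\delta_n$. The $n$-regions containing $p$ cover a neighbourhood of $p$, so $\phi$ is continuous.

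For (1), note that $T_n$ meets $S^2$, so \eqref{tail} gives $d(T_n,X^-)\to\infty$ uniformly in $p$. Fix $n$. The set $A$ meets finitely many $n$-regions; choose a point of $\Hyp^3$ in the hull of each. For $p\in A$, the ray to $\phi(p)$ from the point chosen for $U_n$ lies in $T_n$. The given ray stays within distance $1$ of this one after a time independent of $p$.

For (2), each lifted leaf of $\lambda$ is a limit of lifts of a subsequence of the $\beta_n$, and their images have diameter at most $2\delta_n$. A region that meets a boundary line or a standard horodisc contains it. Its hull then contains the corresponding parabolic point.
\end{proof}

\subsection{Surface Groups}

Now let $N$ be the quotient of an arbitrary Kleinian surface group $H=\pi_1S$, with limit set $\Lambda$. Let $H$ also act on $\Hyp^2$ with finite covolume, and identify $S$ with $Y/H$, where $Y$ is the complement of the open standard horodiscs. Let $\lambda^\pm\subset Y$ be the lift of the geodesic lamination formed by the accidental curves and the ending laminations on the side $N^\pm$. Let $\sim$ be the smallest closed equivalence relation on $S^1$ that relates the endpoints of each leaf of $\lambda^+$ and of $\lambda^-$.

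\begin{theorem}\label{surf}
There is a Cannon--Thurston map $\Phi:S^1\to\Lambda$, and $\Phi(a)=\Phi(b)$ if and only if $a\sim b$.
\end{theorem}

Passing to a subgroup of finite index changes neither $\lambda^\pm$ nor the conclusion. By residual finiteness we may therefore assume that every subsurface facing a degenerate end has $\chi\le-3$. Choose $\ep$ small enough for all of them. Let $f:\Hyp^2\to\Hyp^3$ be the equivariant map that lifts $S\to S\times\{0\}$ on $Y$ and, on each horodisc, takes rays towards the centre isometrically to rays towards the centre of the corresponding horoball.

\begin{lemma}\label{sides}
There are continuous equivariant maps $\phi^\pm:\Hyp^2\to S^2$ with the following properties, where $r_p^\pm$ is the ray from $f(p)$ to $\phi^\pm(p)$.
\begin{enumerate}
\item $d(r_p^\pm(t),X^\mp)\to\infty$ as $t\to\infty$, uniformly for $p$ in compact sets.
\item The map $\phi^\pm$ is constant on each leaf of $\lambda^\pm$. It sends each standard horodisc, and each lift of an accidental curve on its side, to the corresponding parabolic point.
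\item If $R$ faces a geometrically finite end on the side $N^\pm$, then $\phi^\pm$ maps the interior of $\til R\cap Y$ into $S^2\setminus\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\phi^+$ on each closed geodesic subsurface $R$ cut out by the positive accidental curves. By (2) the definitions agree where they overlap. The negative side is symmetric.

If $R$ faces a degenerate end, apply Proposition \ref{endmap} to $\pi_1R$, taking the lift of that end as the positive half. Our $X^-$ lies in the corresponding set for $\pi_1R$, since it misses the lifted end and the open horoballs adjacent to it.

If $R$ faces a geometrically finite end, lift a homeomorphism, in the natural homotopy class, from the interior of $R\cap S$ onto $\Omega_R/\pi_1R$. Extend it continuously as prescribed by (2). To check (1), put a parabolic point of $R$ at $\infty$. In suitable coordinates $(u,s)$,
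\[
\Omega_R\supset\{\operatorname{Im}u>C\},\qquad X^-\subset\{\operatorname{Im}u\le C,\ s\le C\}.
\]
Given $D$, the rays from a compact set to $\infty$, or to points with $\operatorname{Im}u$ large enough, therefore stay at distance at least $D$ from $X^-$ after a uniform time. Apart from finitely many such half-planes and their parabolic points, the image of a compact subset of $\til R$ is relatively compact in $\Omega_R$. As $\Omega_R$ is disjoint from the closure of $X^-$, (1) follows.
\end{proof}

Define $F:\Hyp^2\times\R\to\Hyp^3$ by $F(p,\pm t)=r_p^\pm(t)$ for $t\ge0$. The {\bf wall} over a properly embedded line $m\subset\Hyp^2$ is $W(m)=F(m\times\R)$.

\begin{lemma}\label{wall}
The map $F$ is proper, and $\diam F(\{p\}\times\R)\to0$ as $p\to\infty$. There is $C_0$ such that, if $p,q\in Y$ lie on opposite sides of $m$ and at distance more than $C_0$ from it, then every path from $f(p)$ to $f(q)$ meets $W(m)$.
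\end{lemma}

\begin{proof}
The quotient map $\bar F:(\Hyp^2/H)\times\R\to N$ is proper on $S\times\R$ by Lemma \ref{sides}(1). Over a cusp, $\bar F(p,t)$ lies at depth $|t|$ plus the depth of $p$. So $\bar F$ is proper. It induces an isomorphism of fundamental groups, so $F$ is proper and has the same degree. Thus $r_p^\pm$ leaves every compact set as $p\to\infty$, and \eqref{vis} gives the statement about diameters.

We compute the degree at $(x,0)\in S\times\R=N^0$, with $x$ in the interior of $S$. For large $T$ all its preimages lie in the interior of $S\times[-T,T]$. So the degree is, up to sign, the intersection number of $\bar F(\partial(S\times[-T,T]))$ with the ray $\{x\}\times[0,\infty)$. The image of $\partial S\times\R$ lies in the closed cusps, and that of $S\times\{-T\}$ misses $N^+$. Neither contributes. The image of $S\times\{T\}$ misses $N^-$. It is homotopic to $S\times\{0\}$ with its boundary staying in the closed cusps, so it meets $\{x\}\times\R$, and hence the ray, algebraically once. The degree is $\pm1$.

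By properness and compactness of $Y/H$, there is $C_0$ such that $F^{-1}(f(p))\subset B(p,C_0)\times\R$ for all $p\in Y$. Let $\Delta$ be the side of $m$ containing $p$. The degree of $F|_{\Delta\times\R}$ is locally constant off $W(m)$. It is $\pm1$ at $f(p)$ and $0$ at $f(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
{\bf Existence.} We show that $f|_Y$ has a limit at every $\xi\in S^1$. Let $\alpha$ be a closed geodesic that fills $\Hyp^2/H$. It is not a power of a simple curve, so it is loxodromic in $N$. Choose $o\in Y$ off its lifts, and centre the Klein ball at $f(o)$. For a lift $m$ of $\alpha$, let $\Delta(m)$ be the closed half-plane bounded by $m$ that omits $o$.

Let $m$ leave every compact set. Then $f(m)$ does so too, and stays at bounded distance from an axis, so $\diam f(m)\to0$. By Lemma \ref{wall}, $W(m)$ approaches $S^2$ and its diameter tends to $0$. Let $q\in\Delta(m)\cap Y$. If $d(q,m)\le C_0$, then $f(q)$ is at bounded hyperbolic distance from $W(m)$. Otherwise $[f(o),f(q)]$ meets $W(m)$, so $f(q)$ lies on a radius between $W(m)$ and $S^2$. Hence
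\begin{equation}\label{small}
\diam f(\Delta(m)\cap Y)\to0.
\end{equation}

If $\xi$ is not parabolic in $\Hyp^2$, the ray $[o,\xi)$ crosses infinitely many lifts $m$. Each $\Delta(m)$ contains all points of $\Hyp^2$ near $\xi$, so \eqref{small} gives the limit. Suppose $\xi$ is parabolic, with stabilizer $\langle\tau\rangle$. The complementary region of the lifts of $\alpha$ at $\xi$ has finitely many sides modulo $\tau$. So $Y$ is covered by the $\tau$-translates of a compact set and of finitely many half-planes, bounded by lifts of $\alpha$, whose closures omit $\xi$. By \eqref{small}, the $f$-images of the parts of these translates in $Y$ converge to the fixed point of $\tau$ in $S^2$. This is the limit at $\xi$.

Thus $\Phi$ exists. By Lemma \ref{wall}, $\phi^\pm(p)\to\Phi(\xi)$ as $p\to\xi$ in $Y$. So $\Phi$ sends both endpoints of a leaf of $\lambda^\pm$ to the constant value of $\phi^\pm$ on it, which we call the {\bf value} of the leaf. As $\Phi$ is continuous, $a\sim b$ implies $\Phi(a)=\Phi(b)$.

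\smallskip
\noindent{\bf Point preimages.} Suppose $\Phi(a)=\Phi(b)=z$ with $a\ne b$. If $z$ is parabolic, with stabilizer $\langle\tau\rangle$, it suffices to treat the case $b=\tau a$. Indeed, that case relates each point $a$ of the fibre to all $\tau^ka$, and hence to a fixed point of $\tau$ in $S^1$. If $\tau$ has two such fixed points, they are the endpoints of a leaf. So we assume that either $z$ is not parabolic or $b=\tau a$.

Take $p_n\to a$ and $q_n\to b$ in $Y$, with $q_n=\tau p_n$ in the parabolic case. The segments $\sigma_n=[f(p_n),f(q_n)]$ converge to $z$. After passing to a subsequence and possibly exchanging the two sides, we claim:
\begin{equation}\label{oneside}
\text{for compact $A\subset\Hyp^2$ and large $n$, $\sigma_n$ misses $r_p^-$ for all $p\in A$.}
\end{equation}
Suppose first that $z$ is not the centre of a peripheral horoball. Then $z$ is not in the image of both $\phi^+$ and $\phi^-$. Otherwise, by Lemma \ref{sides}(1), a ray to $z$ would recede from $X^+\cup X^-=X$ and so end in such a horoball. Say $z\notin\phi^-(\Hyp^2)$. Then the closed rays in \eqref{oneside} form a compact set omitting $z$, and the claim follows.

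If $z$ is such a centre, put it at $\infty$. Let $x_n$ be the point of its horosphere vertically above $f(p_n)$. We may assume that all $x_n$ lie in $X^+$. Since $\tau$ is a Euclidean translation, $\sigma_n$ has bounded height and bounded horizontal distance from $x_n$, and $x_n\to\infty$. So a ray from a fixed compact set that meets $\sigma_n$ passes within bounded distance of $x_n$, at a time tending to infinity. Lemma \ref{sides}(1) now gives \eqref{oneside}.

Let $m\subset Y$ be a properly embedded line whose ideal endpoints $e,e'$ separate $a$ from $b$. For large $n$, Lemma \ref{wall} shows that $\sigma_n$ meets $r^+_{u_n}\cup r^-_{u_n}$ for some $u_n\in m$. If the $u_n$ are unbounded, a subsequence of these sets shrinks to $\Phi(e)$ or $\Phi(e')$. If they are bounded, \eqref{oneside} applies. Therefore
\begin{equation}\label{hit}
z\in\phi^+(m)\cup\{\Phi(e),\Phi(e')\}.
\end{equation}

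Let $\ell\subset\Hyp^2$ be the geodesic from $a$ to $b$. By \eqref{hit}, any leaf of $\lambda^+$ crossing $\ell$ has value $z$. Such a leaf cannot cover an accidental curve: it would be the axis of $\tau$, which does not separate $a$ from $\tau a$.

Nor can it cover a leaf of the ending lamination of a subsurface $R$. If it did, all nearby leaves would also cross $\ell$ and have value $z$. By minimality and equivariance, the value would be locally constant on the set of leaves in $\til R$. The non-peripheral boundary leaves of one complementary region have the same value, since consecutive ones share an endpoint. So the value would be constant along compact transversals, and $\pi_1R$ would fix $z$. This is absurd.

Hence $\ell$ is a leaf of $\lambda^+$ or lies in a complementary region. If the region covers an ideal polygon or a crown, its consecutive vertices are related and its other ideal points are limits of vertices. So in these cases $a\sim b$.

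It remains to exclude that $\ell$ lies in the interior of $\til R$, with $R$ facing a geometrically finite end. Then both arcs of $S^1\setminus\{a,b\}$ meet the limit set of $\pi_1R$ in $S^1$. The fibre $\Phi^{-1}(z)$ contains no nonempty open subset of this limit set. If it did, finitely many translates of that subset would cover the limit set, and $\pi_1R$ would be elementary. So we can choose limit points $e,e'$ of $\pi_1R$, one in each arc, that do not map to $z$. Join them by a line $m$ in the interior of $\til R\cap Y$. By Lemma \ref{sides}(3), $\phi^+(m)$ misses $\Lambda$, which contradicts \eqref{hit}.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $(M,P)$ be a pared manifold with incompressible boundary. Let $N$ be any hyperbolic structure on it and $M_{gf}$ a geometrically finite one. Then $i:\til{M_{gf}}\to\til N$ extends continuously to the compactifications. Two boundary points have the same image exactly when they are related by $\RR$, the smallest closed equivalence relation that relates the two endpoints of every leaf of every lift of an ending lamination of $N$.
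\end{theorem}

\begin{proof}
Let $H$ be an end subgroup. Theorem \ref{surf}, applied to $\rho_0|_H$ and $\rho_1|_H$, gives maps $\Phi_j:S^1\to\Lambda_j(H)$ with fibre relations $\sim_j$, and
\[
\partial H=\{(\Phi_0(s),\Phi_1(s)):s\in S^1\}.
\]
By Theorem \ref{cover}, $\rho_0|_H$ has no degenerate ends. The two actions have the same parabolics, so $\sim_0$ is contained in $\sim_1$. Thus $\partial H$ is a graph. By Theorem \ref{red}, $G$ has a Cannon--Thurston map $\Phi$, and by Section \ref{ct} it extends $i$.

Every lift of an ending lamination of $N$ occurs among the laminations of $\rho_1|_H$ for some end subgroup $H$. The endpoints of its leaves in $\Lambda_0(G)$ are the $\Phi_0$-images of their endpoints in $S^1$, so $\Phi$ identifies them. As $\Phi$ is continuous, it is constant on $\RR$-classes.

Conversely, by Theorem \ref{cover}, each leaf for $\rho_1|_H$ either covers an accidental curve, and then $\Phi_0$ identifies its endpoints, or is a lifted leaf of an ending lamination of $N$. So the pullback of $\RR$ by $\Phi_0$ is a closed equivalence relation containing the generators of $\sim_1$. Hence any two points of $\Lambda_0(H)$ with the same image under $\Phi$ are $\RR$-related. This also holds trivially for cusp subgroups. If now $\Phi(a)=\Phi(b)$ with $a\neq b$, Theorem \ref{red} gives a point $e$ with $a\,\RR\,e$ and $e\,\RR\,b$.
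\end{proof}

\end{document}
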